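\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lv}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bH}{\mathbf{H}}
\setlist[enumerate]{itemsep=0.2pt,topsep=0.2pt}

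\begin{document}

\title{Potential Automorphy and the Sato--Tate Conjecture for K3 Surfaces with Large Picard Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the first part we prove potential automorphy for symmetric powers of ordinary two-dimensional Galois representations over a quadratic extension of a totally real field. The extension may have both real and complex places. In the second part we deduce the Sato--Tate conjecture, and the meromorphic continuation of all tensor $L$-functions of the transcendental motive, for two classes of K3 surfaces: those of Picard rank $\ge18$ over a totally real field, and those of Picard rank $\ge 19$ over any quadratic extension of a totally real field.
\end{abstract}

\tableofcontents

\section{Backgrounds}
\subsection{Introduction and Notations}

Let $X$ be a K3 surface of geometric Picard rank $\rho$ over a number field $k$. Let $T\subset H^2(X_\bbC,\Q(1))$ be the transcendental part, of dimension $22-\rho$, and let $T_p$ be its $p$-adic realization. The main theorem of Gu \cite{Gu} states that if $k$ is totally real and $\rho\ge17$, then $T$ is potentially modular and $X$ satisfies the Hasse--Weil conjecture.

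The $L$-function of $T$ is the first of an infinite family. Let $\ST(X)$ be a maximal compact subgroup of the motivic Galois group of $T$. Each place $v$ outside a finite set $S$ has a Frobenius class $x_v$ in $\ST(X)$. For a representation $\xi$ of $\ST(X)$ put
\[L^S(\xi,s)=\prod_{v\notin S}\det\big(1-\xi(x_v)q_v^{-s}\big)^{-1}.\]
We call such an Euler product \emph{nice} if it has the following three properties. It extends meromorphically to $\bbC$. It satisfies a functional equation for $s\mapsto 1-s$, once Gamma factors and finitely many Euler factors are supplied. It has neither zeros nor poles on $\mathrm{Re}(s)\ge1$.

\begin{thm}\label{main}
Suppose that one of the following holds:
\begin{enumerate}
\item[(1)] $k$ is totally real and $\rho\ge18$;
\item[(2)] $k$ is any quadratic extension of a totally real field and $\rho\ge19$.
\end{enumerate}
Then $L^S(\xi,s)$ is nice for every nontrivial irreducible representation $\xi$ of $\ST(X)$. Consequently the classes $x_v$ are equidistributed in $\ST(X)$. Moreover, $T$ is potentially automorphic and the Hasse--Weil conjecture holds for $X$.
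\end{thm}

Thus for $\rho\ge18$ the conclusion of \cite{Gu} extends from one $L$-function to all of them, and for $\rho\ge19$ the base field need not be totally real.

\begin{eg}
Let $F=\Q(\sqrt2)$ and $K=\Q(\sqrt[4]2)$. The field $K$ is neither totally real nor CM. Let $A/K$ be a non-CM elliptic curve that is not geometrically isogenous to its conjugate over $F$. The Kummer surface of $\mathrm{Res}_{K/F}A$ falls under (1), and the Kummer surface of $A\times A$ falls under (2). By Serre's results on open images and ordinary primes, Theorem \ref{potaut} also applies to every $\Sym^aH^1(A)$ for suitable $p$. So $A$ itself satisfies the Sato--Tate conjecture. The same holds over any quadratic extension $K/F$ with $F$ totally real and $K$ not totally real.
\end{eg}

In both cases of the theorem, the main point is a two-dimensional representation over a field $K$ that is at most quadratic over a totally real field. In (2) it is $K=k$. In (1) it is the field cut out by $\det T_p$. Potential automorphy of all symmetric powers is known when $K$ is totally real \cite{BLGGT} or CM \cite{ACC}. These cases underlie the work of Johansson \cite{Joh} and N.~Taylor \cite{NT} on abelian surfaces. The argument of \cite{Gu} for $\rho=18$ quotes \cite{ACC}, although $K$ can have mixed signature. For such $K$, Boxer, Calegari, Gee and Pilloni \cite{BCGP} proved the potential modularity of elliptic curves. To our knowledge, only finitely many symmetric powers were accessible from that result.

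We induce the symmetric power down to the totally real field. Every Hodge--Tate weight then occurs twice, and we look for the result in the coherent cohomology of $U(m,m)$. The principle that semisimplicity of the Sen operator forces classicality is due to Pan \cite{Pan}. It was carried out for $\mathrm{GSp}_4/\Q$ in \cite{BCGP2}, using the theory of Rodr\'iguez Camargo \cite{RC}. We implement it through a periodic complex in category $\OO$. Our representations cause two further difficulties. They are induced, so we must bound the induced locus in a Hida family. They also have a repeated Frobenius eigenvalue at $p$ in the case of even symmetric powers.

Chapter 2 introduces the representations we treat. Chapter 3 places them in a Hida family, and Chapter 4 proves classicality. Chapter 5 deduces potential automorphy, and Chapter 6 proves Theorem \ref{main}.

The statement one would most like is Theorem \ref{main} for all $\rho\ge17$, and we do not prove it. For $\rho=17$ the group $\ST(X)$ contains $\SO(5)$, and its higher representations have Hodge numbers too large for coherent cohomology. We also do not identify the Euler factors at bad places. We use the endoscopic classification \cite{Mok}. So, like \cite{BCGP} and hence \cite{Gu}, our results depend on the twisted weighted fundamental lemma; see the introduction to \cite{BCGP2}.

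We write $\epsilon$ for the cyclotomic character and $C=\bbC_p$, and we fix $\Qp\cong\bbC$. A Galois representation is \emph{automorphic} if its Frobenius eigenvalues are, at almost all places, the Satake parameters of a cuspidal representation of a general linear group, in the usual normalization. For a CM field $M$, we write $M^+$ for the maximal totally real subfield, $c$ for the involution, and $\delta$ for the quadratic character of $M/M^+$.

\subsection{Weakly Regular Automorphic Representations}

Let $M$ be a CM field and let $n$ be even. We call $r:G_M\to\GL_n(\Qp)$ \emph{polarized} if it extends to a homomorphism from $G_{M^+}$ to the group $\mathcal G_n$ of \cite[\S2.1]{CHT} with multiplier $\epsilon^{1-n}$.

A cuspidal representation $\Pi$ of $\GL_n(\mathbb A_M)$, for any $n$, is of \emph{unitary type} if it satisfies three conditions. It is conjugate self-dual and $C$-algebraic. Each entry of its infinitesimal character occurs at most twice at each embedding. Its Asai $L$-function of sign $(-1)^{n-1}$ has a pole at $s=1$.

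\begin{thm}[{\cite[\S9]{FP}, \cite[\S6.11]{BP}}]\label{galois}
If $\Pi$ is of unitary type, there is a semisimple $p$-adic representation of $G_M$ that matches $\Pi$ at every place $v\nmid p$ where $\Pi$ is unramified.
\end{thm}

\begin{lem}\label{descent}
Let $M'/M$ be a solvable extension of CM fields, and let $r$ be a polarized representation of $G_M$. Suppose that $r|_{G_{M'}}$ is irreducible and matches some $\Pi'$ of unitary type. Then $r$ matches some $\Pi$ of unitary type.
\end{lem}

\begin{proof}
We may assume that $M'/M$ is cyclic of prime degree. By \cite{AC}, $\Pi'$ descends to some $\Pi$. The Asai $L$-function of $\Pi'$ is the product of the twists of that of $\Pi$ by the characters of $\Gal(M'^+/M^+)$. So one of these twists has a pole. These characters are totally even, so they extend to finite order Hecke characters of $M$. Hence a finite order twist of $\Pi$ is of unitary type, and $\Pi$ has a Galois representation. It agrees with $r$ on $G_{M'}$, so after twisting $\Pi$ by a character of $\Gal(M'/M)$ it equals $r$. Now $\Pi$ is conjugate self-dual. It has no self-twist that becomes trivial over $M'$, so the pole occurs in its untwisted Asai $L$-function.
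\end{proof}

\section{Representations of Symmetric Power Type}

In Chapters 2--5, $F$ is totally real and $K/F$ is a quadratic extension that is \emph{not} totally real. We write $\sigma$ for its involution and $\tilde K$ for its Galois closure over $\Q$. Let $m\ge2$ and $n=2m$. Let $p\equiv1\pmod 3$ be a prime that is unramified in $K$ and larger than both $2n+2$ and $[\tilde K:\Q]$.

\subsection{The Large Image Hypothesis}

\begin{defn}\label{type}
A representation $V:G_K\to\GL_m(\Qp)$, unramified almost everywhere, is of \emph{symmetric power type} if the following hold.
\begin{enumerate}
\item[(1)] It preserves a perfect $(-1)^{m-1}$-symmetric form with multiplier $\epsilon^{1-m}\psi$, where $\psi$ is a totally even finite order character of $G_F$.
\item[(2)] At each place above $p$, on an open subgroup of the decomposition group, it has an increasing filtration whose graded pieces are unramified twists of $1,\epsilon^{-1},\dots,\epsilon^{1-m}$.
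\item[(3)] The projective image of $\bar V\oplus\bar V^\sigma$ contains, as a normal subgroup of $2$-power index, the image of $\SL_2(\bbF_p)\times\SL_2(\bbF_p)$ acting by $\Sym^{m-1}\oplus\Sym^{m-1}$.
\end{enumerate}
\end{defn}

\begin{defn}
A CM field $M\supset F$ is \emph{admissible} for $V$ if the following hold.
\begin{enumerate}
\item[(a)] It is Galois over $\Q$, does not contain $K$, and contains an imaginary quadratic field $K_0$ in which $p$ splits.
\item[(b)] Condition (3) still holds on $G_{KM(\zeta_p)}$.
\item[(c)] Let $\Omega$ be the Galois closure over $\Q$ of the field cut out over $M$ by the projectivization of $\Ind_K^F\bar V$. Then $\zeta_p\notin\Omega$.
\end{enumerate}
\end{defn}

Admissible fields exist. Let $M$ be the compositum of the Galois closure of $F$ with a field $K_0$ in which $p$ splits and which is ramified at a prime unramified in $K$. Then (b) holds because $\SL_2(\bbF_p)$ is perfect and $p>[\tilde K:\Q]$. For (c), the group $\Gal(\Omega/\tilde K)$ has no quotient of order $3$, whereas $[\tilde K(\zeta_p):\tilde K]=p-1$.

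Admissibility is preserved by any totally real extension of $M^+$ that is Galois over $\Q$ and linearly disjoint from $\Omega(\zeta_p)$ over $M^+$. It is also preserved by adjoining an imaginary quadratic field that is ramified at a prime unramified in $\Omega(\zeta_p)$.

\subsection{The Induced Representation}

Let $M\supset F$ be a CM field not containing $K$. Then $KM/M^+$ is biquadratic. We write $\sigma$ and $c$ for the involutions of $KM$ fixing $M$ and $KM^+$ respectively. Choose a de Rham character $\chi$ of $G_M$ whose transfer to $G_{M^+}$ is $(\epsilon\delta)^{-m}\psi^{-1}$; see \cite[\S A.2]{BLGGT}. For a character $\theta$ of $G_{KM}$ of $p$-power order, put
\[r_\theta=\Ind_{KM}^M(V\otimes\theta/\theta^c)\otimes\chi .\]
The reduction $\bar r$ of $r_\theta$ does not depend on $\theta$.

\begin{lem}\label{basic}
The representation $r_\theta$ is polarized. Suppose that $M$ is admissible. Then $\bar r|_{G_{M(\zeta_p)}}$ is irreducible. If a lift of $\bar r$ is induced from a proper open subgroup of $G_M$, then that subgroup is $G_{KM}$.
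\end{lem}

\begin{proof}
A character of $G_{KM}$ extends to a map $G_{KM^+}\to\mathcal G_1$ whose multiplier is $\delta$ times its transfer. Tensoring with $V$ multiplies the multiplier by $\epsilon^{1-m}\psi\delta^{m-1}$. The character $\theta/\theta^c$ has trivial transfer, so we obtain the multiplier $\epsilon^{1-n}$. Induction preserves the multiplier \cite[\S2.1]{CHT}.

By (b), the group $\SL_2(\bbF_p)^2$ acts on $\bar r$ through two non-isomorphic irreducible representations of dimension $m$. Their common stabilizer is $G_{KM}$. This gives irreducibility. A subgroup from which a lift is induced has index less than $p$, so its image contains $\SL_2(\bbF_p)^2$. It therefore has index $2$ and stabilizes one of the two constituents.
\end{proof}

\section{Hida Families on $U(m,m)$}

In this chapter and the next, $M$ is admissible and $r=r_\theta$. We assume that $\bar r$ comes from a regular algebraic, conjugate self-dual, cuspidal representation $\pi$ that is ordinary at $p$. After an admissible solvable base change we may also assume the following.
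\begin{enumerate}
\item[(B1)] $M/M^+$ is unramified at all finite places. Outside a finite set $S$ of places, which split in $M$ and include those above $p$, both $r$ and $\pi$ are unramified.
\item[(B2)] At $v\in S$ the representation $\bar r$ is trivial and $v$ splits in $KM$. If $v\nmid p$, then $q_v\equiv1\pmod p$, $r$ is unipotently ramified and $\pi_v$ has Iwahori fixed vectors. If $v\mid p$, then $[M_v:\Q_p]>n(n-1)/2+1$ and $\zeta_p\in M_v$; moreover $\theta$ is trivial at $v$, $\chi$ is crystalline at $v$, and the filtration of Definition \ref{type}(2) exists over $M_v$.
\item[(B3)] $M^+$ is a quadratic extension of a field containing $F$. In particular $d=[M^+:\Q]\ge2$.
\end{enumerate}

\subsection{Construction of the Family}

Let $G$ be the restriction of scalars to $\Q$ of the quasi-split group $U(m,m)$ of $M/M^+$. Let $\Phi$ be the set of embeddings $M\to\Qp$ extending a fixed embedding of $K_0$. Then $G_C=\prod_{\tau\in\Phi}\GL_n$. We use the Shimura datum whose cocharacter $\mu$ is $(1^m,0^m)$ in each factor.

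Fix a Borel subgroup $B$ of $G_{\Q_p}$. Let $T_0$ be the maximal compact subgroup of its torus, and let $N_0$ be a compact open subgroup of its unipotent radical. Let $\OO_E$ be the ring of integers of a large finite extension $E/\Q_p$.

By (c) there is a prime $\ell\not\equiv1\pmod p$ that splits completely in $\Omega$ and is unramified for $\bar r$. Above $\ell$ the Frobenius elements act on $\bar r$ by scalars, so $\bar r$ is decomposed generic. In the same way, (c) provides the usual auxiliary place $v_a$, which makes the level neat and at which all lifts are unramified. We take the tame level $U^p$ to be Iwahori at the places of $S$ not above $p$, small at $v_a$, and hyperspecial elsewhere.

Let $\m$ be the maximal ideal of the Hecke algebra attached to $\bar r$. Since $\bar r$ is irreducible, the Borel--Serre boundary has no cohomology at $\m$ (\cite{Sch}; compare \cite[\S2.4]{ACC}). By \cite[Theorem 1.1]{CS}, the mod $p$ cohomology localized at $\m$ is then concentrated in the middle degree, at every level.

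Let $\bH$ be the completed cohomology in the middle degree, localized at $\m$, with coefficients in $E$. By concentration, it is a direct summand of a finite sum of copies of $C^0(U_p,E)$, for $U_p\subset G(\Q_p)$ compact open and small.

Let $\bM$ be the dual of the integral ordinary part of $\bH$, and let $\Lambda$ be the Iwasawa algebra of the pro-$p$ part of $T_0$. The module $\bM$ is finite free over $\Lambda$. Let $\bT$ be the Hecke algebra acting on it, including the operators at $p$.

Classical points of regular weight are dense in $\bT$. By \cite{Mok} they have cuspidal base change. So $\bT$ is reduced, and it carries a polarized ordinary representation $r_\bT$ lifting $\bar r$.

For $v\mid p$, let $R_v$ be the reduced, $p$-torsion free ring parametrizing a lift of $\bar r|_{G_{M_v}}$ together with the characters $\chi_1,\dots,\chi_n$ on the graded pieces of some stable flag. It is finite and birational over the ordinary ring of \cite[\S3.3.2]{Tho15}. At the other places of $S$ we take the unipotent lifting ring, and at $v_a$ the unrestricted one.

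\begin{prop}\label{patch}
There are a power series ring $R_\infty$ over the completed tensor product of these local rings, a map $\Lambda[[z_1,\dots,z_g]]\to R_\infty$, and an $R_\infty$-module $\bM_\infty$ with the following properties. The module $\bM_\infty$ is finite free over $\Lambda[[z_1,\dots,z_g]]$ and has full support on $R_\infty$. Also $\bM_\infty/(z_1,\dots,z_g)=\bM$, on which $R_\infty$ acts through the global deformation ring. In particular, $r$ defines a point $x$ of $\bT[1/p]$.
\end{prop}

\begin{proof}
This is the ordinary patching argument with Ihara avoidance of \cite[\S4]{Ger} and \cite[\S\S6, 8]{Tho12}, with $\bM$ in place of algebraic modular forms. The Galois side is unchanged. The group $\bar r(G_{M(\zeta_p)})$ is adequate because it is irreducible and $p>2n+2$. By (B2) and \cite[Proposition 3.14]{Tho15}, $R_v$ has one irreducible component over each component of weight space, and it has the expected dimension.

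The automorphic side of that argument uses four facts.
\begin{enumerate}
\item[(i)] $\bM\ne0$. This holds because $\pi$ descends to a cuspidal representation of $G$ that is discrete series at infinity \cite{Mok}.
\item[(ii)] At Taylor--Wiles level the module is free over $\Lambda[\Delta]$, with the expected coinvariants, where $\Delta$ is the group of diamond operators. Also, its reduction modulo the maximal ideal of $\OO_E$ is unchanged when characters of order $p$ are imposed at the Iwahori places. Both statements follow from concentration in one degree.
\item[(iii)] The Hecke algebras carry Galois representations satisfying the local conditions. This follows from the density of regular classical points.
\item[(iv)] The projectors at Taylor--Wiles places identify the module of parahoric level with the module of hyperspecial level. This is a statement about smooth representations of $\GL_n$ \cite[\S5]{Tho12}. It applies because our modules are torsion free and their classical points have generic local components.
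\end{enumerate}
Finally, $r$ satisfies all the local conditions. At $v\mid p$ we interleave the filtrations of its two summands. So $r$ gives a point of $R_\infty/(z_1,\dots,z_g)$, and this point lies in the support of $\bM$.
\end{proof}

\subsection{The Galois Action}

The Sen weights $k_{\tau,i}$ of $r_\bT$, for $\tau\in\Phi$ and $1\le i\le n$, are \'etale coordinates on weight space. For $\tau\in\Phi$ let $r^\tau_\bT$ be the corresponding conjugate of $r_\bT$ under $\Gal(M/K_0)$.

\begin{lem}\label{units}
The weights of the points $y$ of $\bT[1/p]$ at which $r_y$ is induced lie in a finite union of affine subspaces of codimension at least $2$.
\end{lem}

\begin{proof}
By Lemma \ref{basic} we have $r_y=\Ind_{KM}^MV_y$. Reducing modulo $p$ shows that the polarization pairs $V_y$ with $V_y^c$. So $\omega=\det V_y$ satisfies $\omega\omega^c=\epsilon^{m(1-n)}$.

For each embedding $\tilde\tau$ of $KM$ above some $\tau\in\Phi$, the weight $w_{\tilde\tau}$ of $\omega$ is a sum of $m$ of the $k_{\tau,i}$. The two embeddings above $\tau$ use complementary subsets. There are finitely many choices of subsets, and for each choice the $2d$ linear forms $w_{\tilde\tau}$ are independent.

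Let $u$ be a unit of $KM$ with $uu^c=1$. By class field theory, the sum $\sum_{\tilde\tau}w_{\tilde\tau}\log\tilde\tau(u)$ is a constant independent of $y$. It remains to find two such units whose vectors $(\log\tilde\tau(u))_{\tilde\tau}$ are linearly independent.

The rank of this group of units is the number of complex places of $KM^+$, which is positive. By (B3), $M^+$ has an involution $\kappa$ fixing $F$. Extend it to $KM$ so that it fixes $KK_0$. The units fixed by $\kappa$ have half the rank. So both eigenspaces of $\kappa$ contain a unit of infinite order. The two resulting vectors are nonzero, and they lie in different eigenspaces for the permutation action of $\kappa$.
\end{proof}

A hat will denote completion at $x$ after inverting $p$. The congruence relation \cite{Wu} applies to $G\times\mathrm{Res}_{K_0/\Q}\mathbb G_m$, which is of Hodge type. Together with Chebotarev's theorem, it shows that each $g\in G_M$ acts on $\bM$ as a root of the characteristic polynomial of $\Sigma(g)$. Here $\Sigma$ is $\bigotimes_\tau\wedge^mr_\bT^\tau$, up to a Tate twist and possibly a dual. These only change the sign and the origin of the Sen weights, and we suppress them.

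\begin{prop}\label{tensor}
There are an open subgroup $G'\subset G_M$ and a $\hat\bT$-module $\bM_0$ such that $\hat\bM\cong\Sigma\otimes_{\hat\bT}\bM_0$ as $\hat\bT[G']$-modules.
\end{prop}

\begin{proof}
We first claim that every divisor of $\bT[1/p]$ contains a point $y$ at which the monodromy group of $\bigoplus_\tau r_y^\tau$ contains $\prod_\tau\SL_n$. By Baire's theorem and Lemma \ref{units}, we may choose $y$ so that $r_y$ is not induced and its weights satisfy at most one independent $\Q$-linear relation. By Sen's theorem \cite{Sen}, the monodromy group has rank at least $nd-1$.

Its $d\ge2$ projections are isomorphic to one another, so each has rank $n$. A connected reductive subgroup of $\GL_n$ of rank $n$ is a Levi subgroup. Since $r_y$ is irreducible and not induced, each projection is $\GL_n$. An identification between two factors would lower the rank by $n-1\ge3$. This proves the claim. In the same way, the monodromy at each generic point of $\bT$ is $\prod_\tau\GL_n$.

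Next we show that $\bM$ is $\Sigma$-isotypic at each generic point, following Nekov\'a\v r \cite{Nek}. Choose $G'$ so that its Zariski closure $H$ in $\GL(\Sigma\oplus\bM)$ is connected at each generic point. The congruence relation holds on all of $H$. So the weights of a maximal torus on $\bM$ are among its weights on $\Sigma$. As $\Sigma$ is minuscule, $\bM$ is $\Sigma$-isotypic for a Levi factor of $H$.

The Lie algebra of the unipotent radical of $H$ is then a sum of constituents of $\Sigma\otimes\Sigma^\vee$. Each such constituent has a nonzero vector of weight zero. If the radical were nontrivial, a unipotent element $u\ne1$ would commute with the torus. For a general $t$ in the torus, $tu$ would be non-semisimple on $\bM$ and yet killed by a separable polynomial. So the radical is trivial.

By the claim and Burnside's theorem, the map $\hat\bT[G']\to\mathrm{End}(\Sigma)$ is surjective outside codimension $2$. Its kernel kills $\hat\bM$, because it does so generically and $\hat\bM$ is torsion free. Thus $\mathrm{End}(\Sigma)$ acts on $\hat\bM$ outside codimension $2$. Since $\hat\bM$ is free over the regular ring $\hat\Lambda$, this action extends everywhere. Morita equivalence finishes the proof.
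\end{proof}

\subsection{The Sen Operators}

We now extend scalars to $C$. Let $\lambda$ be the weight of $x$, with maximal ideal $\m_\lambda\subset\hat\Lambda$. Let $\Theta_\tau$ be the Sen operator of $r^\tau_{\hat\bT}$, defined as a limit over Artinian quotients.

After a shift, the weights at $x$ are $0,0,1,1,\dots,m-1,m-1$. By Hensel's lemma the underlying module splits as $\bigoplus_jD_{\tau,j}$, with each summand free of rank two. Modulo $\m_\lambda$, the operator $N_{\tau,j}=\Theta_\tau-j$ on $D_{\tau,j}$ has trace zero and square zero. We write $i$ for a pair $(\tau,j)$.

\begin{defn}
Let $h_1,\dots,h_l$ be commuting operators on a module $Y$, with $\sum h_i^2=0$. Let $\Cl$ be the Clifford algebra on anticommuting generators $\gamma_i$ with $\gamma_i^2=1$. The operator $\sum h_i\otimes\gamma_i$ on $Y\otimes\Cl$ has square zero. We call $Y$ \emph{acyclic} if its kernel equals its image.
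\end{defn}

Acyclicity is unchanged by taking the linear dual, and it passes to direct summands.

\begin{prop}\label{nonacyclic}
The module $\big(\bigotimes_iD_i\big)\otimes\bM_0/\m_\lambda$, with the operators $N_i$, is not acyclic.
\end{prop}

\begin{proof}
The module $\hat\bM$ is a sum of copies of $\bM_0$, so we may replace $\bM_0$ by $\hat\bM$. The pairs $(D_i,N_i)$ come from the local lifting rings. So we can form
\[Y_\infty=\Big(\bigotimes_iD_i\Big)\otimes\hat\bM_\infty/\m_\lambda ,\]
on which $z_1,\dots,z_g$ is a regular sequence. By Nakayama's lemma, if $Y_\infty/(z_1,\dots,z_g)$ is acyclic, then so is $Y_\infty$. It therefore suffices to find one prime at which $Y_\infty$ is not acyclic.

At each $v\mid p$, the representation $r$ is a sum of two ordinary representations of dimension $m$. Twist the second by the unramified character sending Frobenius to $1+t$. This defines a map $\hat R_\infty/\m_\lambda\to C[[t]]$. Let $\mathfrak q$ be its kernel. By Proposition \ref{patch}, $\mathfrak q$ lies in the support of $\hat\bM_\infty/\m_\lambda$. Each summand has distinct weights, so all the $N_i$ vanish modulo $\mathfrak q$.

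The characters $\chi_1,\dots,\chi_n$ are pairwise distinct modulo $\mathfrak q$. Over the locus where they are distinct, the scheme of stable flags with these graded pieces maps to $\mathrm{Spec}\,R_v$ by a proper monomorphism. Its image is dense and $R_v$ is reduced, so this map is an isomorphism. Hence there is a stable flag over the localization at $\mathfrak q$.

By Sen's theorem, the Sen operator of $r\oplus\bigoplus\chi_a$ lies in the image of the group algebra. This holds on Artinian quotients, and hence in the limit. So $\Theta_\tau$ preserves the flag and acts on the graded pieces by their weights. These weights are constant modulo $\m_\lambda$. Thus, in a suitable basis of $D_i$ at $\mathfrak q$,
\[N_i=a_ie_i,\qquad e_i=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad a_i\in\mathfrak q .\]

The elements $e_i\gamma_i$ generate an exterior algebra, over which $(\bigotimes_i C^2)\otimes\Cl$ is free. So at $\mathfrak q$ our complex is a sum of Koszul complexes on the $a_i$, with coefficients in the nonzero finite module $(\hat\bM_\infty/\m_\lambda)_{\mathfrak q}$. By Nakayama's lemma it is not exact.
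\end{proof}

\section{Classicality}

This chapter proves the following statement.

\begin{thm}\label{classical}
The tame Hecke eigenvalues of $x$ occur in the coherent cohomology of an automorphic vector bundle on a toroidal compactification of the Shimura variety of $G$.
\end{thm}

\subsection{Locally Analytic Functions}

Let $\g=\mathrm{Lie}\,G_C$. Let $P_\mu$ be the parabolic subgroup attached to $\mu$, and let $\lv$ be the Lie algebra of its Levi factor. We write $Z(\g)$ and $Z(\lv)$ for the centres of the enveloping algebras, and $z=d\mu\in Z(\lv)$.

Let $\mathcal S$ be the inverse limit of the spaces underlying the adic toroidal compactifications, over all levels and cone decompositions. Let $\OO^\la$ be its sheaf of functions that are locally analytic at $p$ and smooth away from $p$. A representation $W$ of $P_\mu$ gives an equivariant bundle on the flag variety, and hence a sheaf $\OO^\la\otimes W$ through the Hodge--Tate period map.

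We use the following results of \cite[\S\S5--7]{RC}; see also \cite[\S4]{BCGP2}.
\begin{enumerate}
\item[(S1)] The space $H^a(\mathcal S,\OO^\la)^{U^p}$ consists of the locally analytic vectors in the completed cohomology of degree $a$ with coefficients in $C$.
\item[(S2)] The bundle of nilpotent radicals of the parabolics kills $\OO^\la$. So if $W$ is a representation of the Levi factor, then $Z(\lv)$ acts on $\OO^\la\otimes W$, commuting with $\g$ and $G(\mathbb A_f)$. The algebra $Z(\g)$ acts through the Harish-Chandra map $Z(\g)\to Z(\lv)$.
\item[(S3)] The Sen operator on the spaces in (S1) is $-z$.
\item[(S4)] The sheaf $H^a(\g,\OO^\la\otimes W)$ is the direct limit, over all levels, of a canonically extended automorphic bundle. This expresses the computation of pro-Kummer-\'etale cohomology by the geometric Sen operator.
\end{enumerate}

Ordinary vectors killed by a power of $\m_\lambda$ are locally analytic, by the adjunction for ordinary parts \cite{Em}. They are cut out by operators that commute with $Z(\lv)$. So $Z(\lv)$ acts on $\hat\bM$.

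Let $\vartheta$ be the point of $Z(\lv)$ whose coordinates are $(0,\dots,m-1\mid0,\dots,m-1)$ at each $\tau$. The two blocks have distinct entries, so the completion of $Z(\lv)$ at $\vartheta$ is a power series ring. Its variables $h_1,\dots,h_{nd}$ are the coordinates on the Cartan subalgebra, centred at $\vartheta$.

\begin{lem}\label{horizontal}
The $\vartheta$-part of $\hat\bM/\m_\lambda$ is not acyclic for the operators $h_1,\dots,h_{nd}$.
\end{lem}

\begin{proof}
We define a second action of $Z(\lv)$ on $\hat\bM=\bigotimes_\tau\wedge^mr^\tau_{\hat\bT}\otimes\bM_0$. The algebra $Z(\g)$ acts through $\hat\Lambda$. A symmetric polynomial in the first $m$ variables at $\tau$ acts on $\wedge^mr^\tau_{\hat\bT}$ through the $m$ commuting copies of $\Theta_\tau$.

The two actions agree on $Z(\g)$. By (S3) and Proposition \ref{tensor} they agree on $z$. The algebra $Z(\lv)\otimes_{Z(\g)}\mathrm{Frac}\,\hat\Lambda$ is a product of fields, indexed by the choice of a subset of size $m$ at each $\tau$. The values of $z$ on these factors are the corresponding sums of the $k_{\tau,i}$, which are distinct. So $z$ generates this algebra. Since $\hat\bM$ is torsion free, the two actions coincide.

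Hence the $\vartheta$-part is $\bigotimes_iD_i\otimes\bM_0$. Modulo $\m_\lambda$, the coordinates of the first block act by the $N_i$ and those of the second block by the $-N_i$. The differential is therefore $\sum N_i(\gamma_i-\gamma_i')$, and Proposition \ref{nonacyclic} applies.
\end{proof}

\subsection{A Periodic Complex}

Let $P$ be the antidominant projective object in a regular integral block of category $\OO$ for $(\g,B)$. Let $h_a$ be coordinates on the Cartan subalgebra, centred at a point lying over the infinitesimal character of the block.

We recall two results of Soergel \cite{Soe}. First, $Z(\g)$ acts on $P$ through the quotient of $C[h]$ by the Weyl invariants of positive degree. In particular $\sum h_a^2$ kills $P$. Second, the functor $\mathbb V=\mathrm{Hom}(P,-)$ turns wall-crossing for a simple reflection $s$ into $C[h]\otimes_{C[h]^s}-$.

\begin{lem}\label{periodic}
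The homology of $\sum h_a\gamma_a$ on $P\otimes\Cl$ is finite dimensional.
\end{lem}

\begin{proof}
Let $P'$ be the projective cover of an infinite dimensional simple object. We must show that $\mathrm{Hom}(P',P)$ is acyclic. Since $P$ is self-dual, this module is dual to $\mathbb VP'$.

The object $P'$ is a direct summand of an object obtained by wall-crossing. So $\mathbb VP'$ is a summand of $C[h]\otimes_{C[h]^s}Y=Y\oplus h_1Y$ for some $Y$. Here we have made an orthogonal change of coordinates so that $s$ negates $h_1$ and fixes the other $h_a$.

Define $\partial(y+h_1y')=y'$. Then $\partial h_1+h_1\partial=1$, and $\partial$ commutes with $h_a$ for $a>1$. So $\partial\gamma_1$ is a contracting homotopy.
\end{proof}

\subsection{Proof of Theorem \ref{classical}}

\emph{Step 1: a cohomological functor.} Let $\iota$ be the map to $\mathcal S$ from the same set with its constructible topology. Iterating $\mathcal F\to\iota_*\iota^*\mathcal F$, and truncating at the cohomological dimension, gives a functorial finite acyclic resolution. Apply it to $\OO^\la\otimes W$ and take $U^p$-invariant global sections. We obtain a bounded complex $\mathcal C_0(W)$, exact in $W$. It carries actions of $\g$, of $G(\Q_p)$ and of the tame Hecke algebra. From now on $Z(\lv)$ acts on it \emph{through the factor} $\OO^\la$.

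Choose an integral tame Hecke operator $b$ that vanishes at $x$ and is a unit at each of the finitely many maximal ideals $\m'\ne\m$ of level $U^p$. Let $\mathcal C(W)$ be the fibre of $\mathcal C_0(W)\to\mathcal C_0(W)[1/b]$. For $J$ in the integral category $\OO$, or a bounded complex in it, put
\[E^a(J,W)=\mathrm{Ext}^a_\g\big(J,\mathcal C(W)\big)^{T_0N_0},\]
localized at $\vartheta$ and at the tame eigenvalues of $x$.

The group $B(\Q_p)$ acts on $\mathrm{Ext}$ through both arguments, and this action is smooth. Indeed, each cochain is the image of a vector that is analytic for an open subgroup. The Lie algebra acts by null-homotopic maps, and we may integrate the homotopy. So taking invariants is exact.

Thus $E^*$ is cohomological in both variables. For $J$ a single module, it vanishes outside a range of degrees that does not depend on $J$. For a finite dimensional representation $Y$ of $G$ we have
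\begin{equation}\label{adj}
E^*(J\otimes Y,W)=E^*(J,Y^\vee\otimes W).
\end{equation}
Assume that the theorem is false. By (S4),
\begin{equation}\label{vanish}
E^*(Y,W)=0\quad\text{for all finite dimensional }Y\text{ and all }W .
\end{equation}

\emph{Step 2: Verma modules.} Fix $t$ in the torus of $B(\Q_p)$ that strictly contracts $N_0$. Let $U_t=\sum_{u\in N_0/tN_0t^{-1}}ut$ act on $\bH^{N_0}$, and let $\alpha$ be its eigenvalue at $x$, which is a unit. The same sum defines an operator $U$ on $E^a(J,W)$. Put $f=U-\alpha/\lambda(t)$.

Consider the modules that split as a direct sum of a part on which $f$ is nilpotent and a part on which $f$ is bijective. They are closed under kernels, cokernels and extensions. On them, the nilpotent part is an exact functor.

Let $\Delta(\nu)$ be a Verma module. The element $b$ removes all the completed cohomology other than $\bH$. Since $\bH$ is a summand of copies of $C^0(U_p,E)$, the Poincar\'e lemma shows that $\mathrm{Ext}^*_\g(\Delta(\nu),\bH^\la)$ is concentrated in degree zero. Its $T_0N_0$-invariants are the $N_0$-invariant vectors of weight $\nu$. On these, $U=\nu(t)^{-1}U_t$, and $U_t$ is compact on each Banach step \cite{Em}. So the splitting above exists. There are three cases.
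\begin{enumerate}
\item[(i)] If $\nu$ is not in the dot orbit of $\lambda$, the localization at $\vartheta$ is zero by (S2).
\item[(ii)] Suppose that $\nu\ne\lambda$ is in this orbit. The weight $\lambda$ is the highest in its orbit, so $|\alpha\nu(t)/\lambda(t)|>1$. Since $U_t$ has norm at most $1$ on $\bH^{N_0}$, the nilpotent part is zero.
\item[(iii)] If $\nu=\lambda$, the nilpotent part is a finite dimensional space $\mathcal N$ of ordinary vectors, in one degree. It has the dual of the $\vartheta$-part of $\hat\bM/\m_\lambda$ as a $Z(\lv)$-direct summand.
\end{enumerate}

Let $\nu_0=(0,1,\dots,n-1)$ at each $\tau$, and let $J_0=\Delta(\nu_0)$. This module has the most singular infinitesimal character, and it is both projective and injective. Let $Y$ be the irreducible representation of highest weight $\lambda-\nu_0$. A Verma flag of $J_0\otimes Y$ contains $\Delta(\lambda)$ exactly once. So the nilpotent part of $E^*(J_0\otimes Y,1)$ is $\mathcal N$.

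More generally, $E^*(J_0\otimes Y'',1)$ splits for every finite dimensional $Y''$, and its nilpotent part lies in that same single degree.

\emph{Step 3: passing to a regular block.} Let $W$ be a representation of the Levi factor on which $z$ acts by a scalar $j$. Only one point of $Z(\lv)$ lies over the infinitesimal character of $J_0$. By (S2), it follows that $z+j-e$ is nilpotent on $E^*(J_0,W)$, for a constant $e$ that does not depend on $W$. We have localized at $\vartheta$, so $E^*(J_0,W)=0$ except for one value $j=j_0$.

Any representation $W$ of $P_\mu$ is filtered by the weights of $z$. Hence $E^*(J_0,W)=E^*(J_0,\mathrm{gr}^{j_0}W)$.

Let $\omega$ be the character of the Levi factor that adds $m$ to the second block of $\vartheta$. The shifted point is regular. Every representation of the Levi factor is a summand of the restriction of a representation of $G$. So we can choose $Y'$ such that $\mathrm{gr}^{j_0}Y^\vee$ is a summand of $\mathrm{gr}^{j_0}(Y'^\vee\otimes\omega)$. We can then choose $Y''$ such that the latter is a summand of $\mathrm{gr}^{j_0}Y''^\vee$. By \eqref{adj} we obtain inclusions of direct summands
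\[E^*(J_0\otimes Y,1)\subset E^*(J_0\otimes Y',\omega)\subset E^*(J_0\otimes Y'',1),\]
compatible with $f$ and with $Z(\lv)$.

By (S2), only the block of $\vartheta+\omega$ contributes to the middle term. The component of $J_0\otimes Y'$ in this block is projective and injective, so it is a sum of copies of $P$. Therefore $E^*(P,\omega)$ splits, and its nilpotent part $\mathcal N'$ lies in one degree. Moreover $\mathcal N$ is a summand of a sum of copies of $\mathcal N'$.

Again by (S2), the endomorphisms $h_a$ of $P$ act on $\mathcal N'$ as the coordinates $h_a$ of $Z(\lv)$ at $\vartheta$.

\emph{Step 4: conclusion.} Let $Q$ be a long finite segment of the complex
\[\cdots\to P\otimes\Cl\to P\otimes\Cl\to\cdots .\]
By Lemma \ref{periodic}, its homology is finite dimensional except at the two ends. By \eqref{vanish} and the bound on degrees, $E^a(Q,\omega)=0$ for $a$ far from the ends.

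Now compute the same groups term by term. The nilpotent part of the resulting spectral sequence has a single row, namely $\mathcal N'\otimes\Cl$ with the differential $\sum h_a\gamma_a$. So $\mathcal N'$ is acyclic, and hence so is $\mathcal N$. This contradicts Lemma \ref{horizontal}. \qed

\section{Potential Automorphy of Symmetric Powers}

\subsection{Automorphy of the Induced Representation}

\begin{thm}\label{lifting}
Let $M$ be admissible for $V$. Suppose that $\bar r$ comes from a regular algebraic, conjugate self-dual, ordinary cuspidal representation. Then every $r_\theta$ matches a representation of unitary type.
\end{thm}

\begin{proof}
By Lemma \ref{descent} we may assume (B1)--(B3). Theorem \ref{classical} gives a class in coherent cohomology with the eigenvalues of $r_\theta$.

By \cite{HZ}, the coherent cohomology of the boundary is built from two kinds of factor. One is the Betti cohomology of $\GL_j/M$ for $j\ge1$. The other is the coherent cohomology of a smaller unitary group. Both have Galois representations, by \cite{Sch} and by induction on $m$. So the boundary only yields reducible representations, and our class is interior.

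It therefore comes from a square integrable automorphic representation of $G$ \cite{Har}. Its infinitesimal character is regular for the Levi factor, so each entry occurs at most twice. By \cite{Mok}, its base change is an isobaric sum of cuspidal representations, each of which is a twist of one of unitary type by an algebraic Hecke character. Theorem \ref{galois} and the irreducibility of $r_\theta$ show that there is only one summand.
\end{proof}

\subsection{Removing the Induction}

\begin{thm}\label{potaut}
Let $V_1,\dots,V_l$ be of symmetric power type, for the same $K/F$ and the same $p$. Their dimensions may differ. Then there is a totally real Galois extension $F'/F$ such that every $V_i|_{G_{KF''}}$ is automorphic whenever $F\subset F''\subset F'$ and $F'/F''$ is solvable.
\end{thm}

\begin{proof}
Choose $M$ admissible for all the $V_i$. By Lemma \ref{basic} and \cite[Proposition 3.3.1]{BLGGT}, there is a totally real $F'\supset M^+$ over which all the $\bar r$ become ordinarily automorphic. We may take it Galois over $\Q$ and linearly disjoint over $M^+$ from the fields $\Omega(\zeta_p)$. Fix $V=V_i$ and $F''$. We rename $F''$ as $F$ and $KF''$ as $K$.

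Let $K_1$ be an imaginary quadratic field that is ramified at a prime unramified in all the fields above, and put $M_1=FK_1$. Apply Theorem \ref{lifting} over the admissible field $F'K_0K_1$, and then apply Lemma \ref{descent}. Two choices of $\chi$ differ by a character with trivial transfer, so this choice does not matter. We find that $\Ind_{KM_1}^{M_1}(V\otimes\theta/\theta^c)$ is automorphic for every character $\theta$ of $G_{KM_1}$ of $p$-power order. The automorphic representation is a twist of one of unitary type, so Theorem \ref{galois} applies to it.

It remains to separate $V$ from $V^\sigma$. We do this by twisting, an idea that goes back to \cite{HST}. The automorphic representation just obtained is invariant under twisting by the quadratic character of $KM_1/M_1$. So its base change to $KM_1$ is a sum of two cuspidal representations of $\GL_m$. After a twist we obtain such a sum $\Pi(\nu)$ that matches
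\[V\oplus V^\sigma\nu,\qquad\text{where }\ \nu=\frac{\theta^\sigma\theta^c}{\theta\,\theta^{\sigma c}} .\]

Write $\Pi(1)=\pi\boxplus\pi^\sigma$. Strong multiplicity one gives
\[\Pi(\nu)\boxplus\big(\Pi(\nu^{-1})\otimes\nu\big)=\Pi(1)\boxplus\big(\Pi(1)\otimes\nu\big).\]
If $\nu\ne1$, then $\nu^m\ne1$. Comparing central characters then shows that
\begin{equation}\label{sep}
\Pi(\nu)=\pi_1\boxplus(\pi_2\otimes\nu),\qquad\pi_1,\pi_2\in\{\pi,\pi^\sigma\}.
\end{equation}

Call a place $w\nmid p$ of $KM_1$ \emph{good} if the place of $F$ below it splits in $M_1$, is unramified in $K$, and has $V$ and $\pi$ unramified above it. If $\theta$ is unramified above that place too, then $\Pi(\nu)$ matches $V\oplus V^\sigma\nu$ at $w$, by Theorem \ref{galois}. If $w$ is good and fixed by $\sigma$, then both $\pi$ and $\pi^\sigma$ match $V$ at $w$.

Suppose that $\pi$ fails to match $V$ at a good place $w$, and that $\pi^\sigma$ fails at a good place $w'$. Both places are then totally split over $F$. By Grunwald--Wang, we can choose $\theta$ unramified above the places of $F$ below $w$ and $w'$, with $\nu(w)$ and $\nu(w')$ of arbitrarily large order. We may thus assume that $\nu(w)$ is not a ratio of two Frobenius eigenvalues of $V\oplus V^\sigma$ at $w$, and likewise at $w'$. Then \eqref{sep} forces $\pi_1$ to match $V$ at both places, a contradiction.

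So, after relabelling, $\pi$ matches $V$ at every good place. The good places have density one, so $\pi^\sigma$ does not have this property. It follows that $\pi^c=\pi$, and $\pi$ descends to a representation $\pi_0$ over $K$.

Let $\delta_1$ be the quadratic character of $KK_1/K$. Repeat the construction with another field $K_2$, and compare the two results over $KK_1K_2$. We find that one of $\pi_0$ and $\pi_0\otimes\delta_1$ matches $V$ at all places of $K$ whose residue characteristic splits in $K_2$, outside a finite set that does not depend on $K_2$. Suppose that each of the two failed at some place outside this set. Choosing $K_2$ split at both places gives a contradiction. So one of them matches $V$ almost everywhere.
\end{proof}

\section{K3 Surfaces with Large Picard Rank}

\subsection{Galois Representations Associated to K3 Surfaces}

Let $\mathcal E$ be the field of Hodge endomorphisms of $T$. The Hodge group is the special orthogonal or the unitary group of $T$ over $\mathcal E$ \cite{Zar}, and the Mumford--Tate conjecture holds \cite{And}. For $\rho\ge18$ this leaves four possibilities for the identity component of $\ST(X)$:
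\begin{enumerate}
\item[(i)] a torus, when $X$ has complex multiplication;
\item[(ii)] $\SO(3)$, when $\rho=19$;
\item[(iii)] $U(2)$, when $\rho=18$ and $\mathcal E$ is imaginary quadratic;
\item[(iv)] $\SO(4)$, when $\rho=18$ and $\mathcal E=\Q$.
\end{enumerate}

The classes $x_v$ do not depend on $p$. For the orthogonal groups other than $\SO(4)$ they are determined by characteristic polynomials. In the other cases we also apply \cite[Corollary 2.3.1]{Kis} to the Kuga--Satake variety. So we may choose $p$ depending on $\xi$.

\begin{lem}\label{primes}
In cases (ii) and (iv) there are infinitely many primes $p\equiv1\pmod3$ with the following properties. The space $T_p$ is split and contains a self-dual Galois stable lattice. The surface $X$ has good ordinary reduction at every place above $p$. The image of $G_k$ modulo $p$ contains the commutator subgroup of $\SO(T)(\bbF_p)$.
\end{lem}

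\begin{proof}
Over a finite extension of $k$, the ordinary places have density one \cite{BZ}. Take primes that split completely in a large Galois field containing this extension, $\zeta_3$, and the square root of the discriminant of $T$. Outside a set of density zero, these have the first two properties. The third holds for large $p$, by the adelic open image theorem \cite{CM}.
\end{proof}

At such a prime the Newton and Hodge polygons agree. So $T_p$ has a filtration whose graded pieces are unramified twists of $\epsilon$, $1$ and $\epsilon^{-1}$.

We use Brauer induction in the usual way. Let $F$ be a totally real subfield of $k$, and let $F'/F$ be a totally real Galois extension. To prove that $L^S(\xi,s)$ is nice, it suffices to treat the restriction of $\xi$ to $kF''$, twisted by a finite order character of $G_{F''}$, for each $F''$ with $F'/F''$ solvable.

In case (i), $T_p$ is potentially a sum of algebraic Hecke characters. The theorem then follows from the results of Hecke and Brauer; see \cite{Joh}.

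\subsection{The Geometric Picard Rank $19$}

Here $\ST(X)$ is $\SO(3)$ or $\SO(3)\times\{\pm1\}$. Put $\eta=\det T_p$ and $T^0=T_p\otimes\eta$. An irreducible $\xi$ has the form $\xi_a(T^0)\otimes\eta^e$, where $\xi_a$ is the representation of $\SO(3)$ of dimension $2a+1$. The case $a=0$ is classical.

For $a>0$, put $V=\xi_a(T^0)\otimes\epsilon^{-a}$. It is orthogonal with multiplier $\epsilon^{-2a}$, and it satisfies Definition \ref{type}(2). Let $F\subset k$ be totally real, of index at most $2$.

Suppose first that $k$ is totally real, or that $T^0\cong(T^0)^\sigma$. In the latter case $T^0$ extends to an $\SO_3$-valued representation of $G_F$. So in both cases $V$ is defined over a totally real field. There it is regular, ordinary and orthogonal with even multiplier, and it is residually irreducible on the cyclotomic subgroup for large $p$. By \cite[Corollary 4.5.2]{BLGGT}, solvable descent and quadratic base change, the conclusion of Theorem \ref{potaut} holds for $V$.

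Otherwise some Frobenius element has different traces on $T^0$ and $(T^0)^\sigma$. These traces are rational numbers independent of $p$. So the two reductions are non-isomorphic for large $p$. By Lemma \ref{primes} and Goursat's lemma, Definition \ref{type}(3) holds. Thus Theorem \ref{potaut} applies with $K=k$.

In either case, the $L$-functions produced by Brauer induction are twisted standard $L$-functions of cuspidal representations of $\GL_{2a+1}$. These are nice. The case $a=1$ shows that $T$ is potentially automorphic.

\subsection{The Geometric Picard Rank $18$}

Now $k=F$ is totally real.

In case (iii), $T_p=\Ind_{F\mathcal E}^FW$, where $W$ belongs to a regular, conjugate self-dual compatible system of rank two. It is odd, because complex conjugation is an isometry of $T$. An irreducible $\xi$ is either induced from some $\Sym^aW\otimes(\det W)^b$, or it extends one of these with $a+2b=0$. In the second case it is orthogonal of odd dimension. If $a=0$, we obtain Hecke $L$-functions. If $a>0$, the compatible system in question is regular, odd, polarizable and irreducible. Then \cite[Theorem 5.4.1]{BLGGT} and Brauer induction give the result.

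For case (iv), let $K$ be the field cut out by $\det T_p$, and choose $p$ large as in Lemma \ref{primes}.

\begin{lem}\label{spin}
There are representations $\phi,\phi':G_K\to\GL_2(\Qp)$, and a totally even finite order character $\psi$ of $G_F$, with the following properties. Both determinants equal $\epsilon^{-1}\psi$. On $G_K$, the representation $T_p$ is a twist of $\phi\otimes\phi'$. If $K\ne F$, then $\phi'=\phi^\sigma$, and $T_p$ is a twist of an Asai representation of $\phi$. Finally, $\phi$ and $\phi'$ satisfy Definition \ref{type}(2).
\end{lem}

\begin{proof}
Each complex conjugation interchanges the two extreme Hodge pieces of $T$. So its trace on $T$ is $0$ or $\pm2$. Twist $T_p$ by a quadratic character of $G_F$ so that the trace $-2$ does not occur. Then every complex conjugation has trace $1$ on the representation
\[T_p\oplus\det T_p:G_F\to\SO_5=\mathrm{PGSp}_4 .\]

By Tate's theorem that $H^2(G_F,\Q/\mathbb Z)=0$, this lifts to $\mathrm{GSp}_4(\Qp)$ with multiplier $\epsilon^{-1}\psi$, where $\psi$ has finite order. An involution in $\mathrm{GSp}_4$ with trace $1$ on the five-dimensional representation has multiplier $-1$. So $\psi$ is totally even.

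The preimage of $\SO_4$ in $\mathrm{GSp}_4$ consists of the pairs in $\GL_2\times\GL_2$ with equal determinants. The other component of $\mathrm O_4$ interchanges the two factors. This gives $\phi$ and $\phi'$.

Locally at $p$, the ordinary filtration puts the image in a Borel subgroup. The ratio of the two diagonal characters of $\phi$ is an unramified twist of $\epsilon$ on an open subgroup, and their product is $\epsilon^{-1}\psi$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in case (iv)]
Up to a twist by a character of $G_F$, an irreducible $\xi$ is of one of the following forms:
\begin{enumerate}
\item[(a)] $\Ind_K^F(\Sym^a\phi\otimes\Sym^b\phi')$, with $a\ne b$ if $K\ne F$;
\item[(b)] an Asai representation of $\Sym^a\phi$, with $K\ne F$.
\end{enumerate}
We may assume that $(a,b)\ne(0,0)$ in (a) and that $a>0$ in (b), since the remaining case is a finite order character.

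If $K$ is totally real, the symmetric powers in question are simultaneously potentially automorphic by \cite[Corollary 4.5.2]{BLGGT}. Otherwise they are of symmetric power type, by Lemmas \ref{primes} and \ref{spin}. Indeed, the projective image of $\bar\phi\oplus\bar\phi^\sigma$ lies between $\SO_4(\bbF_p)$ and its commutator subgroup, which has index $2$. So Theorem \ref{potaut} applies.

In both cases we obtain, for each field $F''$ in the Brauer induction, cuspidal representations $\pi_a$ and $\pi_b'$ over $KF''$ that match $\Sym^a\phi$ and $\Sym^b\phi'$. The monodromy group of $T_p$ contains $\SO_4$. So neither representation is a twist of the dual of the other. Hence the twisted Rankin--Selberg $L$-functions of $\pi_a\times\pi'_b$, in the unitary normalization, are nice \cite{Sha}. This settles (a). It also settles (b) when $K\subset F''$.

In the remaining case, the two twisted Asai $L$-functions of $\pi_a$ have meromorphic continuations and functional equations, and they do not vanish on $\mathrm{Re}(s)\ge1$ \cite{Sha}. Their product is a twisted Rankin--Selberg $L$-function of $\pi_a\times\pi_a'$, which has no pole there. So both are nice.

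Finally, $T$ is automorphic over $KF'$, by Ramakrishnan's theorem on $\GL_2\times\GL_2$ \cite{Ram}.
\end{proof}

In every case, equidistribution follows from Serre's criterion \cite[Appendix to Chapter I]{Ser}. The zeta function of $X$ is built from $L(T,s)$, from Dedekind zeta functions, and from the Artin $L$-function of the N\'eron--Severi group. So the Hasse--Weil conjecture for $X$ follows as well. This completes the proof of Theorem \ref{main}.

\end{document}
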